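\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,width=6in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
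\DeclareMathOperator{\inte}{int}

\title[Local dimension at every point]{Local dimension at every point for homogeneous iterated function systems without exact overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be the self-similar measure of a homogeneous iterated function system $\{\lambda x+t_j\}_{j=1}^m$ on $\bbR$ without exact overlaps, with all probabilities smaller than $|\lambda|$. We prove that $\mu$ has local dimension exactly $1$ at \emph{every} point of any compact set that is covered twice by copies of its own interior. No separation or Diophantine condition is assumed. In particular, the Bernoulli convolution with any transcendental parameter $\lambda\in((\sqrt5-1)/2,1)$ has local dimension $1$ at every interior point of its support. By the same method, every line of irrational slope through the open unit square meets the Sierpi\'nski carpet in a set of dimension exactly $\log 8/\log 3-1$. We also show that the upper bound in Furstenberg's intersection conjecture is an equality for all linked pairs of sufficiently thick missing-digit sets.
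\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and our main results}

Let $\Phi=\{\varphi_j(x)=\lambda x+t_j\}_{j=1}^m$ be a homogeneous iterated function system (IFS) on $\bbR$, with $0<|\lambda|<1$, and let $p=(p_j)_{j=1}^m$ be a probability vector with positive entries. The associated \emph{self-similar measure} is the unique Borel probability measure satisfying $\mu=\sum_j p_j\,\mu\circ\varphi_j^{-1}$. For a word $w=j_1\dots j_n$ put $\varphi_w=\varphi_{j_1}\circ\dots\circ\varphi_{j_n}$. We say that $\Phi$ has \emph{exact overlaps} if $\varphi_w=\varphi_{w'}$ for two distinct words. The \emph{local dimension} of $\mu$ at $x$ is
\[
\dim(\mu,x)=\lim_{r\to0}\frac{\log\mu([x-r,x+r])}{\log r},
\]
when the limit exists.

The exact overlaps conjecture predicts that, in the absence of exact overlaps, $\dim(\mu,x)=\min\{1,\sum_jp_j\log p_j/\log|\lambda|\}$ for $\mu$-almost every $x$. Hochman \cite{Hochman} proved this under exponential separation. It was then established for Bernoulli convolutions by Varj\'u \cite{Varju}, for algebraic contractions by Rapaport \cite{Rapaport}, for rational translations by Rapaport and Varj\'u \cite{RV}, and for algebraic translations by Feng and Feng \cite{FF}. Proofs of the full conjecture on the line were recently given in \cite{OpenAI} and by Kittle and Kogler \cite{KK}.

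These results concern typical points. Many questions about overlaps concern a prescribed point: the number of expansions of a given number, the section of a fractal by a given line, or the intersection of two given Cantor sets. For such questions sharp \emph{upper} bounds on the size are known. Shmerkin \cite{Shmerkin} proved under exponential separation that no point carries more mass than expected, and he and Wu \cite{Wu} proved Furstenberg's conjecture on intersections of Cantor sets. Much less is known about \emph{lower} bounds. Covering and thickness arguments \cite{FS,HKY,Yavicoli} show that the size is exponentially large at every point, but they do not give the expected exponent. To our knowledge, that exponent has been reached at all points only where the measure is known to have a density, for instance for almost every Bernoulli convolution with $\lambda$ close to $1$; see \cite{JSS}.

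We show that a crude lower bound, if it is robust, always improves to the sharp one. Call a nonempty compact set $I\subset\bbR$ \emph{doubly covered} by $\Phi$ if there is $k\ge1$ such that every $x\in I$ lies in $\varphi_w(\inte I)$ for at least two words $w$ of length $k$. This is a finite and open condition, in the spirit of the recurrent compact sets of Moreira and Yoccoz \cite{MY}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Phi=\{\lambda x+t_j\}_{j=1}^m$ have no exact overlaps, and suppose that $\max_jp_j<|\lambda|$. If $I$ is doubly covered by $\Phi$, then
\[
\dim(\mu,x)=1\quad\text{for every }x\in I,
\]
and the limit is uniform on $I$.
\end{theorem}

The point of the theorem is the lower bound $\mu([x-r,x+r])\ge r^{1+o(1)}$. The proof also gives the opposite inequality, which is due to Shmerkin \cite{Shmerkin} under exponential separation. The condition on $p$ cannot be relaxed to allow $\max_jp_j>|\lambda|$, since then the lower local dimension is less than $1$ on a dense subset of the support.

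\begin{corollary}\label{cor:bernoulli}
Let $\lambda\in((\sqrt5-1)/2,1)$ be transcendental, or more generally not a root of a nonzero polynomial with coefficients in $\{-1,0,1\}$. Let $\mu$ be the self-similar measure of $\{\lambda x,\lambda x+1\}$ with both probabilities less than $\lambda$. Then for every $x\in(0,1/(1-\lambda))$ we have $\dim(\mu,x)=1$. Moreover, $(2\lambda)^{n+o(n)}$ words in $\{0,1\}^n$ can be continued to an expansion $x=\sum_{k\ge0}\eps_k\lambda^k$.
\end{corollary}

Feng and Sidorov \cite{FS} proved that in this range of $\lambda$ the number of such words grows exponentially for every interior $x$; the corollary identifies the rate. The range is sharp, because for $1/2<\lambda<(\sqrt5-1)/2$ some interior points have a unique expansion.

Our next result concerns the Sierpi\'nski carpet $F\subset[0,1]^2$, the attractor of the eight maps $z\mapsto(z+d)/3$ with $d\in\{0,1,2\}^2\setminus\{(1,1)\}$.

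\begin{theorem}\label{thm:carpet}
If a line $\ell$ of irrational slope meets $(0,1)^2$, then
\[
\dim_H(F\cap\ell)=\dim_B(F\cap\ell)=\frac{\log8}{\log3}-1.
\]
\end{theorem}

By Marstrand's theorem this is the dimension of a typical section. Irrationality is needed: Manning and Simon \cite{MS} showed that for a rational slope the typical section has strictly smaller dimension.

Finally, let $q_1,q_2\ge2$ be multiplicatively independent integers. For $i=1,2$ let $D_i\subset\{0,\dots,q_i-1\}$ have at least two elements, and put
\[
A_i=\Big\{\sum_{k\ge1}d_kq_i^{-k}:d_k\in D_i\Big\},\qquad s_*=\frac{\log\#D_1}{\log q_1}+\frac{\log\#D_2}{\log q_2}-1 .
\]
The theorem of Shmerkin and Wu states that $A_1\cap(uA_2+v)$ has upper box dimension at most $\max\{0,s_*\}$ for all $u\ne0$ and all $v$. A \emph{gap} of a compact subset of $\bbR$ is a bounded component of its complement. The set has \emph{thickness at least $100$} if each gap $G$ is at distance at least $100|G|$ from all other gaps of length at least $|G|$ and from the endpoints of the convex hull. Two compact sets are \emph{linked} if their convex hulls overlap in a nondegenerate interval and neither hull lies in the interior of the other.

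\begin{theorem}\label{thm:twobases}
\begin{enumerate}[(i)]
\item Suppose that $A_1$ and $A_2$ have thickness at least $100$. Whenever $u\neq0$ and $A_1$, $uA_2+v$ are linked,
\[
\dim_H\big(A_1\cap(uA_2+v)\big)=\dim_B\big(A_1\cap(uA_2+v)\big)=s_* .
\]
\item If in addition $0\in D_1\cap D_2$, then $N^{s_*+o(1)}$ positive integers $n\le N$ have all their base $q_i$ digits in $D_i$ for both $i=1,2$.
\item Assume only that $s_*>0$, and let $\eps>0$. Then at least $N^{s_*-o(1)}$ positive integers $n\le N$ have at most $\eps\log N$ base $q_i$ digits outside $D_i$ for both $i=1,2$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) apply, for instance, when $D_i=\{0,\dots,q_i-2\}$ and $q_i\ge102$. We have not tried to optimize the constant $100$. Integers with restricted digits in two bases were first studied by Erd\H os, Graham, Ruzsa and Straus \cite{EGRS}, who gave a condition under which there are infinitely many. For upper bounds on their number see \cite{GMR}. For integers with almost all digits restricted, in several large bases, see \cite{CMS,BC}.

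We do not prove absolute continuity, we do not treat inhomogeneous systems, and we do not show that a doubly covered set exists whenever $m|\lambda|>1$.

\subsection{About the proof}\label{subsec:about}

All the above results follow from two statements, which we formulate in a setting similar to the dynamically driven systems of \cite{Shmerkin}.

A \emph{digit system} consists of a number $\lambda\in(0,1)$, a set $\Omega$ with a map $T:\Omega\to\Omega$, and, for each $\omega\in\Omega$, a nonempty finite alphabet $\Lambda(\omega)$ with digits $t_\omega(i)\in\bbR$ and weights $a_\omega(i)$, $i\in\Lambda(\omega)$. We assume that for some constants $m\ge3$ and $t_*,a_*>0$,
\[
\#\Lambda(\omega)\le m,\qquad|t_\omega(i)|\le t_*,\qquad a_*\le a_\omega(i)\le1 .
\]
A homogeneous IFS corresponds to the case when $\Omega$ is a single point. For a word $w=w_0\dots w_{n-1}$ in $\Lambda^n(\omega)=\prod_{k<n}\Lambda(T^k\omega)$ and $y\in\bbR$, write
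\[
t(w)=\sum_{k<n}\lambda^kt_{T^k\omega}(w_k),\qquad a(w)=\prod_{k<n}a_{T^k\omega}(w_k),\qquad y_w=\lambda^{-n}(y-t(w)).
\]
Fix $R\ge(t_*+1)/(1-\lambda)$. Then for every nonempty word $w$,
\begin{equation}\label{eq:R}
|y_w|\le R\ \Longrightarrow\ |y|\le R-1 .
\end{equation}

A family $I=(I(\omega))_{\omega\in\Omega}$ of subsets of $[-R,R]$ is \emph{covering} if there is $\delta>0$ with the following two properties. Each $I(\omega)$ contains an interval of length $\delta$. For each $y$ within distance $\delta$ of $I(\omega)$ there is a letter $i\in\Lambda(\omega)$ with $y_i\in I(T\omega)$. If there are always two such letters, the family is \emph{doubly covering}. Put
\[
\calN^I_n(\omega,y)=\sum_{w\in\Lambda^n(\omega)}a(w)\,\one\{y_w\in I(T^n\omega)\},\qquad G_n(\omega)=\lambda^n\sum_{w\in\Lambda^n(\omega)}a(w),
\]
and write $\calN_n^+$ for $\calN_n^I$ when $I(\omega)=[-R,R]$ for all $\omega$. By sub- and supermultiplicativity, the following limits exist, where $I$ is a covering family:
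\begin{align*}
\gamma^+&=\lim_{n}\frac1n\log\sup_{\omega,\,y}\calN_n^+(\omega,y),&g^+&=\lim_n\frac1n\log\sup_\omega G_n(\omega),\\
\gamma^-(I)&=\lim_{n}\frac1n\log\inf_{\omega,\,y\in I(\omega)}\calN^I_n(\omega,y),&g^-&=\lim_n\frac1n\log\inf_\omega G_n(\omega).
\end{align*}
Thus $\gamma^\pm$ are the extreme growth rates over points, while $g^\pm$ are the growth rates of the average.

For $s\in\bbZ$ let $\calD_s$ be the partition of $\bbR$ into dyadic intervals whose length lies in $(\lambda^s/2,\lambda^s]$. We write $H(\cdot)$ for Shannon entropy, $H(X;s)$ for the entropy of the cell of $\calD_s$ containing $X$, and $H(X;s'\,|\,s)=H(X;s')-H(X;s)$ for $s'\ge s$.

\begin{definition}\label{def:C}
A digit system has \emph{property} (C) if for every $c>0$ there are $K\in\bbN$ and $c'>0$ such that the following holds for all large $n$. There are sets $\calS_n\subset\bbZ$ and $\Omega_n\subset\Omega$, with $\#\calS_n\le K$, such that
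\begin{enumerate}[(C1)]
\item for all large $N$ and all $\omega$, we have $\#\{0\le i<N:T^{in}\omega\notin\Omega_n\}\le cN$;
\item if $\omega\in\Omega_n$ and $z$ is a random word in $\Lambda^n(\omega)$ with $H(z)\ge cn$, then $H(t(z);(k+1)n\,|\,kn)\ge c'n$ for some $k\in\calS_n$.
\end{enumerate}
\end{definition}

In words, a definite part of the entropy of a word becomes visible in one of boundedly many ranges of scales, which may be arbitrarily deep. The first ingredient is a dichotomy for the extreme growth rates.

\begin{theorem}\label{thm:dichotomy}
Suppose that a digit system has property {\rm(C)}.
\begin{enumerate}[(i)]
\item We have $\gamma^+\le\max\{0,g^+\}$.
\item If $I$ is a covering family and $\gamma^-(I)>0$, then $\gamma^-(I)\ge g^-$.
\end{enumerate}
\end{theorem}

Property (C) is easily derived from exponential separation. The second ingredient shows that for a homogeneous IFS no separation is needed.

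\begin{theorem}\label{thm:C}
Every IFS $\{\lambda x+t_j\}_{j=1}^m$ with $0<\lambda<1$ and without exact overlaps has property {\rm(C)}.
\end{theorem}

Here is the idea of Theorem \ref{thm:dichotomy}(ii). If exponentially many words lead to $x$, then a long block of such a word can be exchanged for another block, at the price of a displacement that only becomes visible much later. Blocks of very different lengths give independent displacements at the same scale. Many independent displacements smooth the position, so for a while the count grows at the average rate instead of the worst one. The use of disjoint blocks of many lengths as independent sources of variance is taken from \cite{OpenAI,KK}, and smoothing by the Berry--Esseen theorem goes back to \cite{Hochman}.

The new difficulty is that $x$ is fixed. The words that dominate the count at one time may be negligible later, and could be exactly those that provide no smoothing at that time. To deal with this we change the weights. Each block is \emph{charged} for the information it reveals in each window of scales. The charges are arranged hierarchically, so that the relevant blocks remain exactly independent. In every window, either the charges are small or the gain from smoothing pays for them. Hence the charged count grows nearly as fast as the worst case. On the other hand, any distribution of words with positive entropy pays a definite total charge. So the true count grows faster than the worst case, which is absurd.

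Theorem \ref{thm:C} is proved by comparing an entropy inequality of Kittle and Kogler with an inequality in the opposite direction for sums of randomly shifted copies.

\subsection{Structure of the article}

Section \ref{sec:prelim} collects facts about entropy and variance. In Section \ref{sec:main} we deduce our main results from Theorems \ref{thm:dichotomy} and \ref{thm:C}. These two theorems are proved in Sections \ref{sec:dichotomy} and \ref{sec:C}, respectively.

\section{Preliminaries on entropy and variance}\label{sec:prelim}

Throughout, $\chi=\log(1/\lambda)$, and $X,Y,X_i$ denote finitely supported real random variables. A cell of $\calD_s$ contains at most $2\lambda^{s-s'}$ cells of $\calD_{s'}$, so
\begin{equation}\label{eq:trivial}
0\le H(X;s'\,|\,s)\le\chi(s'-s)+\log2 .
\end{equation}
Translating $X$ changes $H(X;s)$ by at most $\log 2$. By concavity of conditional entropy, if $X$ and $Y$ are independent then
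\begin{equation}\label{eq:convolution}
H(X+Y;s'\,|\,s)\ge H(X;s'\,|\,s)-2\log 2 .
\end{equation}

For $r>0$ let $\calG_r$ be a uniformly random translate of the partition of $\bbR$ into intervals of length $r$, independent of $X$. Following \cite{KK}, put
\[
V_X(r)=\frac4{r^2}\,\bbE\Var\big(X\,|\,\calG_r\big)\in[0,1],\qquad\calE(X)=\int_0^\infty V_X(r)\frac{dr}r ,
\]
where we condition on the partition and on the cell containing $X$.

\begin{theorem}[{\cite[Theorem 1.3]{KK}}]\label{thm:KK}
If $X_1,\dots,X_k$ are independent and finitely supported, then
\[
\sum_{i=1}^kH(X_i)-H\Big(\sum_{i=1}^kX_i\Big)\le30k\sum_{i=1}^k\calE(X_i).
\]
\end{theorem}

This theorem is used only in Section \ref{sec:C}. The next two lemmas pass from entropy to variance and back.

\begin{lemma}\label{lem:entvar}
For each $\ell\in\bbN$ there is $C_\ell$, depending only on $\ell$ and $\lambda$, such that $H(X;s+\ell\,|\,s)\le3+C_\ell V_X(\lambda^s)$ for all $X$ and $s$.
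\end{lemma}

\begin{proof}
A cell of $\calD_s$ meets at most two cells of $\calG_{\lambda^s}$. So at a cost of $\log2$ we may condition on $\calG_{\lambda^s}$ instead of $\calD_s$. Reveal whether $X$ is within $\lambda^{s+\ell}$ of its conditional mean, at a further cost of $\log2$. If it is, then at most $5$ cells of $\calD_{s+\ell}$ are possible. The other case has probability at most $\lambda^{-2\ell}V_X(\lambda^s)$ by Chebyshev's inequality, and leaves at most $2\lambda^{-\ell}+2$ cells. Since $\log20<3$, the lemma follows.
\end{proof}

Let $\Gamma$ be a standard Gaussian variable independent of $X$. Let $h_X(r)$ be the mutual information between $X$ and $X+r\Gamma$, and put
\[
m_X(r)=r^{-2}\,\bbE\Var(X\,|\,X+r\Gamma).
\]
The function $r^2m_X(r)$ is nondecreasing, and the identity of Guo, Shamai and Verd\'u \cite{GSV} reads
\begin{equation}\label{eq:GSV}
h_X(r)=\int_r^\infty m_X(r')\frac{dr'}{r'} .
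\end{equation}
Also $h_X(r)\le H(X)$, and
\begin{equation}\label{eq:compare}
h_X(r)=H(X;s)+O_\lambda(1)\qquad\text{for }\lambda^{s+1}\le r\le\lambda^{s-1}.
\end{equation}
Indeed, the cell of $X$ has bounded entropy given $X+r\Gamma$, and given the cell, $X$ and $X+r\Gamma$ have bounded mutual information.

\begin{lemma}\label{lem:varent}
Let $X_1,\dots,X_k$ be independent with sum $S$. Take independent copies $\calG^{(i)}_r$ of $\calG_r$ and put $W_i=4r^{-2}\Var(X_i\,|\,\calG_r^{(i)})$. Then
\[
m_S(r)\ge\tfrac1{16}\,\bbE\min\Big\{1,\sum_iW_i\Big\}.
\]
In particular $m_X(r)\ge V_X(r)/16$.
\end{lemma}

\begin{proof}
We may take $r=1$. Conditioning on additional variables can only decrease $\bbE\Var(S\,|\,S+\Gamma)$. So we may assume that each $X_i$ lies in an interval of length $1$ and that $W_i=4\Var X_i$. By conditioning on some of the summands, we may also assume that $\sum_iW_i\le2$.

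Let $S'$ be an independent copy of $S$ and put $U=S-S'$. Then $\bbE U^2=\frac12\sum_iW_i\le1$ and $\bbE U^4\le3(\bbE U^2)^2+\bbE U^2\le4\,\bbE U^2$. Let $\phi$ be the density of $\Gamma$, and let $f\le(2\pi)^{-1/2}$ be the density of $S+\Gamma$. Then
\[
m_S(1)=\frac12\,\bbE\Big[U^2\int\frac{\phi(y-S)\phi(y-S')}{f(y)}\,dy\Big]\ge\frac{\bbE\big[U^2e^{-U^2/4}\big]}{2\sqrt2}\ge\frac{\bbE U^2}{2\sqrt2\,e}.
\]
The last step is Jensen's inequality for the measure $U^2\,d\bbP/\bbE U^2$. Since $4\sqrt2\,e<16$, we are done.
\end{proof}

Finally, we recall the nonuniform Berry--Esseen inequality of Bikelis; see \cite[Chapter V]{Petrov}. If $U$ is a finite sum of independent centred variables bounded by $r$, and $\sigma^2=\Var U>0$, then for an absolute constant $C$,
\begin{equation}\label{eq:BE}
\big|\bbP\{U\le\sigma x\}-\bbP\{\Gamma\le x\}\big|\le\frac{Cr}{\sigma(1+|x|)^3}\qquad(x\in\bbR).
\end{equation}

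\section{Proofs of the main results}\label{sec:main}

In this section we assume Theorems \ref{thm:dichotomy} and \ref{thm:C}. We use them through the following consequence.

\begin{proposition}\label{prop:equal}
Consider a digit system with property {\rm(C)}, a doubly covering family $I$, and $g^+=g^-=g$. If $g>0$, then $\gamma^+=\gamma^-(I)=g$. The condition $g>0$ holds automatically if all weights equal $1$.
\end{proposition}

\begin{proof}
For $0\le\theta\le1$ replace the weights $a$ by $a^\theta$, and let $\gamma(\theta)$ and $g(\theta)$ be the resulting values of $\gamma^-(I)$ and $g^-$. Property (C) does not involve the weights. The function $\gamma(\theta)$ is Lipschitz, $\gamma(0)\ge\log2$, and $g(\theta)\ge g>0$. By Theorem \ref{thm:dichotomy}(ii), $\gamma(\theta)$ never lies in $(0,g)$. Hence $\gamma^-(I)=\gamma(1)\ge g$. On the other hand, $\gamma^-(I)\le\gamma^+\le g$ by Theorem \ref{thm:dichotomy}(i).

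If all weights equal $1$, then $2^n\delta\le\int\calN_n^+(\omega,y)\,dy=2R\,G_n(\omega)$, so $g\ge\log2$.
\end{proof}

\subsection{Self-similar measures}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $\Phi$ by its $2k$-th iterate, we may assume that $\lambda>0$ and that every point of $I$ lies in two of the open sets $\varphi_j(\inte I)$. By compactness, the same is true in a neighbourhood of $I$. So $I$ is a doubly covering family, for $R$ large enough. Put $p_*=\max_jp_j$ and take the weights $a(j)=p_j/p_*$. Then $g^\pm=\log(\lambda/p_*)>0$.

The support of $\mu$ lies in $[-R+1,R-1]$. Hence, by the self-similarity of $\mu$,
\[
\mu([x-\lambda^n,x+\lambda^n])\le p_*^n\calN_n^+(x),\qquad\mu([x-2R\lambda^n,x+2R\lambda^n])\ge p_*^n\calN_n^I(x).
\]
By Theorem \ref{thm:C} and Proposition \ref{prop:equal}, both right-hand sides equal $\lambda^{n+o(n)}$, uniformly for $x\in I$.
\end{proof}

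\begin{proof}[Proof of Corollary \ref{cor:bernoulli}]
The assumption on $\lambda$ rules out exact overlaps. Put $\ell=1/(1-\lambda)$. Since $\lambda^2+\lambda>1$, there is $\eta>0$ with $(1+\eta)/\lambda<\ell-1-\eta$. Let $S=[1+\eta,\ell-1-\eta]$ and $I=[\eps,\ell-\eps]$, where $0<\eps\le\eta$.

Both inverse branches $y\mapsto y/\lambda$ and $y\mapsto(y-1)/\lambda$ map $S$ into $\inte I$. The first branch moves a point of $[\eps,1+\eta)$ into $S$ in boundedly many steps, through points of $\inte I$. By symmetry, the second does the same for $(\ell-1-\eta,\ell-\eps]$. So $I$ is doubly covered for all small $\eps$, and Theorem \ref{thm:main} applies. With all weights equal to $1$, the number of words in the statement lies between $\calN_n^I(x)$ and $\calN_n^+(x)$. The last assertion therefore follows from Proposition \ref{prop:equal}, applied to an iterate as above.
\end{proof}

\subsection{Sections of the carpet}

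\begin{proof}[Proof of Theorem \ref{thm:carpet}]
By the symmetries of $F$, we may assume that the line is $\{z_1+\xi z_2=x\}$ with $\xi\in(0,1)$ irrational and $0<x<1+\xi$. Consider the IFS
\[
\{y\mapsto(y+i+\xi j)/3:(i,j)\in\{0,1,2\}^2\setminus\{(1,1)\}\}.
\]
It has no exact overlaps, since $\xi$ is irrational.

Up to a factor of $3$, the images of $(0,1+\xi)$ are the intervals $i+\xi j+(0,1+\xi)$. Those with $j=0$ cover $(0,3+\xi)$, and those with $j=2$ cover $(2\xi,3+3\xi)$. The other two are $(\xi,1+2\xi)$ and $(2+\xi,3+2\xi)$. So $(\xi,3+2\xi)$ is covered twice. Let $S=[\xi/2,1+\xi/2]$ and $I=[\eps,1+\xi-\eps]$. By compactness, for all small $\eps$ every point of $S$ is mapped into $\inte I$ by two inverse branches. The branch $y\mapsto3y$ moves a point of $[\eps,\xi/2)$ into $S$ in boundedly many steps, and the other end of $I$ is symmetric. So $I$ is doubly covered, and we may assume that $x\in I$.

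Apply Proposition \ref{prop:equal} to an iterate, with all weights equal to $1$. The bound on $\gamma^+$ shows that the line meets at most $(8/3)^{n+o(n)}$ of the level $n$ squares of $F$. This gives the upper bound for the upper box dimension.

For the lower bound fix $1<b<8/3$. For a suitable large $n$, every $y\in I$ has at least $\lceil b^n\rceil$ words $w$ of length $n$ with $y_w\in I$. Start from $x$ and select this many words repeatedly. We obtain a regular tree of nested squares of $F$, all meeting the line. The uniform measure on this tree projects to a measure on the section. A ball of radius $3^{-in}$ meets boundedly many squares of level $in$, so it has measure $O(b^{-in})$. By the mass distribution principle, the section has Hausdorff dimension at least $\log b/\log3$.
\end{proof}

\subsection{Two bases}

Given two compact sets, call a nondegenerate closed interval $E$ \emph{clean} if it lies in both convex hulls and meets no gap of length at least $|E|/10$. If the sets have thickness at least $100$ and are linked, then the intersection $E$ of their hulls is clean. Indeed, each hull shares an endpoint with $E$, so a gap meeting $E$ has length at most $|E|/100$.

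\begin{lemma}\label{lem:clean}
Let $E$ be clean for two sets of thickness at least $100$. Translate one of the sets by at most $|E|/100$, and prescribe two closed intervals of length at most $|E|/50$. Then $E$ contains three disjoint intervals of length $|E|/10$ that are clean for the new pair and avoid the prescribed intervals.
\end{lemma}

\begin{proof}
Let $E_0$ be the open interval obtained by removing a piece of length $|E|/100$ from each end of $E$. After the translation, $E_0$ lies in both hulls and meets no gap of length at least $|E|/10$. By thickness, it meets at most one gap of length at least $|E|/100$ from each set. Remove the closures of these gaps and the prescribed intervals. There remain at most five open intervals, of total length at least $0.74|E|$. They contain at least $7.4-5>2$ disjoint closed intervals of length $|E|/10$, and all of these are clean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twobases}]
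Replacing $A_2$ by $1-A_2$ if necessary, we consider only $u>0$.

\emph{The digit system.} Fix a large integer $k$ and put $\lambda=q_1^{-k}$ and $\Omega=[1,q_2)$. For $u\in\Omega$ let $l\ge0$ be the integer for which $Tu:=uq_1^kq_2^{-l}\in\Omega$. In the coordinate $\log u$, the map $T$ is an irrational rotation. Let $\Lambda(u)$ consist of the pairs $(i,j)$, where $i$ is an integer with $k$ base $q_1$ digits from $D_1$ and $j$ is an integer with $l$ base $q_2$ digits from $D_2$. Leading zeros count as digits. Put $t_u(i,j)=iq_1^{-k}-ujq_2^{-l}$.

A word $w\in\Lambda^n(u)$ then specifies a cylinder of $A_1$ and a cylinder of $y+uA_2$. After magnification by $\lambda^{-n}$ and a translation, this pair of cylinders becomes $(A_1,\,y_w+(T^nu)A_2)$. With all weights equal to $1$ we have $g^\pm=s_*\chi$.

\emph{Property} (C). For distinct $w,w'\in\Lambda^n(u)$ we have $t(w)-t(w')=\alpha-u\beta$, where $(\alpha,\beta)\ne(0,0)$, $|\alpha|,|\beta|\le1$, $\alpha\in\lambda^n\bbZ$ and $\beta\in q_2^{-l_*}\bbZ$. Here $l_*$ is the largest integer with $q_2^{l_*}\le q_2\lambda^{-n}$. There are $O(\lambda^{-2n})$ such pairs $(\alpha,\beta)$. For each of them, the set of $u$ with $|\alpha-u\beta|\le\lambda^{4n}$ is empty or is an interval of length $O(\lambda^{3n})$. Let $\Omega_n$ be the complement of these intervals. Their total length is $O(\lambda^n)$, so (C1) follows from the unique ergodicity of $T^n$. For $u\in\Omega_n$ and a random word $z\in\Lambda^n(u)$ we have $H(t(z);4n)=H(z)$ and $H(t(z);0)=O(1)$. So (C2) holds with $\calS_n=\{0,1,2,3\}$ and $c'=c/5$.

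\emph{A doubly covering family.} Suppose that $A_1,A_2$ have thickness at least $100$. Let $\rho\le1/200$ be positive and less than half the diameter of each $A_i$. Let $I(u)$ be the set of $y$ for which the pair $(A_1,y+uA_2)$ has a clean interval of length at least $\rho$. It contains an interval of length $\rho/2$, consisting of those $y$ for which the left end of $y+uA_2$ lies between $\rho$ and $3\rho/2$ to the left of the right end of $A_1$.

Let $y\in I(u)$, with clean interval $E$, and perturb $y$ by at most $\delta=\rho/100$. Apply Lemma \ref{lem:clean} and keep the outer two of the three intervals. They are at distance at least $\rho/10$, which exceeds $\lambda$ if $k$ is large. Inside each of them, apply the lemma repeatedly until the length lies in $[\rho\lambda,10\rho\lambda)$.

In the last application the parent interval $E'$ has length at most $\lambda/2$. The cylinders given by $\Lambda(u)$ lie in the cells of two grids, each of mesh at least $\lambda$. So at most one point of each grid is within $|E'|/100$ of $E'$, and we prescribe the $|E'|/100$-neighbourhoods of these points. The final interval lies in one cell of each grid. It also lies in the hull of a cylinder in each of these two cells. Otherwise it would meet a gap reaching to a grid point, and such a gap is longer than $|E'|/100$. The final interval is therefore clean for this pair of cylinders. We have found two distinct letters that map the perturbed point into $I(Tu)$. So $I$ is doubly covering, and Proposition \ref{prop:equal} gives
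\begin{equation}\label{eq:twobases}
\gamma^+=\gamma^-(I)=s_*\chi .
\end{equation}

\emph{Proof of} (i). The pair $(A_1,uA_2+v)$ splits into finitely many pairs of cylinders, each similar to some $(A_1,y+u'A_2)$ with $u'\in\Omega$. So the value of $\gamma^+$ bounds the upper box dimension by $s_*$. Since the pair is linked, it has a clean interval. Shrinking this interval as above, we find a pair of cylinders similar to $(A_1,y+u'A_2)$ with $u'\in\Omega$ and $y\in I(u')$. The tree construction in the proof of Theorem \ref{thm:carpet} now shows that the Hausdorff dimension is at least $s_*$.

\emph{Proof of} (ii). It suffices to treat $N=\lambda^{-n}-1$. Choose $l$ with $u=q_2^l\lambda^n\in\Omega$. Then $T^nu=1$. A word $w\in\Lambda^n(u)$ is a pair of integers $(i,j)$, with $kn$ digits from $D_1$ and $l$ digits from $D_2$ respectively. For $y=0$ we have $y_w=j-i$. The sets $A_1$ and $uA_2$ have the same left endpoint, so they are linked and $0\in I(u)$. The only integer in $I(1)$ is $0$, because the two hulls must overlap in an interval. Hence $\calN_n^I(u,0)$ counts exactly the words with $i=j$, and (ii) follows from \eqref{eq:twobases}.

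\emph{Proof of} (iii). Use the same construction with the full digit sets, for which both sets equal $[0,1]$ and have no gaps. Give a letter the weight $e^{-\beta d}$, where $d$ is the number of its digits outside $D_1$ or $D_2$ respectively, and $\beta>0$ is fixed. Then $g^+=g^-\ge s_*\chi>0$. As in (ii), Proposition \ref{prop:equal} gives
\[
\sum_{0\le i\le N}e^{-\beta d(i)}\ge N^{s_*-o(1)},
\]
where $d(i)$ is the total number of forbidden digits of $i$ in the two bases. With $\beta=1/\eps$, the integers with $d(i)>\eps\log N$ contribute $O(1)$ to this sum.
\end{proof}

\section{Proof of Theorem \ref{thm:dichotomy}}\label{sec:dichotomy}

We prove both parts together, by contradiction. In case $(+)$ we suppose that $\gamma:=\gamma^+>\max\{0,g^+\}$, and put $I(\omega)=[-R,R]$ and $\Delta=\gamma-g^+$. In case $(-)$ we suppose that $I$ is covering and $0<\gamma:=\gamma^-(I)<g^-$, and put $\Delta=g^--\gamma$. In both cases $\gamma,\Delta>0$, and we write $\calN_n=\calN_n^I$.

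\subsection{Parameters}

Put $c=\gamma/(12\log m)$, and let $K,c'$ be given by property (C) for this $c$. Fix an integer $C_1\ge\max\{6,24\chi/c'\}$ and set
\[
\theta=\frac{\Delta}{4\chi C_1},\qquad\eps=\min\Big\{\frac\gamma6,\frac{\theta cc'}{20K}\Big\},\qquad\eta=\frac\eps{2\theta}.
\]
Let $M$ be an even integer, large with respect to all of these, and put
\[
L=3M,\qquad P=C_1M,\qquad J=\lfloor\lambda^{-2M}\rfloor,\qquad\kappa=\theta/J .
\]
Below, $C$ and the implied constants in $\lesssim$ and $\gtrsim$ do not depend on $M$. By the definition of the exponents, and by the covering property in case $(-)$, for all $\omega$ and $n\ge1$ we have
\begin{align}
&(+)&\calN_n(\omega,y)&\lesssim e^{(\gamma+\eps)n}\ \text{ for all }y,&G_n(\omega)&\lesssim e^{(g^++\eps)n},\label{eq:plus}\\
&(-)&\calN_n(\omega,y)&\gtrsim e^{(\gamma-\eps)n}\ \text{ for }y\in I(\omega)+[-\delta,\delta],&G_n(\omega)&\gtrsim e^{(g^--\eps)n}.\label{eq:minus}
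\end{align}

\subsection{An estimate over one window}

The next lemma says that smoothing pays for the charges.

\begin{lemma}\label{lem:window}
Let $X_1,\dots,X_{J'}$, with $J'\le J$, be independent and finitely supported, each taking values in an interval of length $\lambda^L$. Let $f_i$ be a function of $X_i$ with
\[
0\le f_i\le\chi P,\qquad\bbE f_i\le H(X_i;P)+2 .
\]
Put $f=\sum_if_i$ and $Y=y+\sum_iX_i$, where $y\in\bbR$, and let $\omega\in\Omega$. In case $(+)$,
\[
\bbE\big[\calN_P(\omega,Y)e^{\kappa f}\big]\le e^{(\gamma+3\eps)P}.
\]
In case $(-)$, provided that $\bbP\{Y\in I(\omega)\}>0$,
\[
\bbE\big[\calN_P(\omega,Y)e^{-\kappa f}\big]\ge e^{(\gamma-3\eps)P}.
\]
\end{lemma}

\begin{proof}
The values of $Y$ lie in an interval of length $J\lambda^L\le\lambda^M$. So in case $(-)$ their convex hull lies in $I(\omega)+[-\delta,\delta]$.

\emph{Case 1: $\sum_iH(X_i;P)\le\eta JP$.} Then $\kappa\,\bbE f\le\eps P/2+2\theta$. In case $(-)$ the claim follows from \eqref{eq:minus} and Jensen's inequality. In case $(+)$ we have $\kappa f_i\le1$, because $J$ is exponential in $M$ while $P$ is linear. By independence, $\bbE e^{\kappa f}\le\exp(2\kappa\,\bbE f)$, and the claim follows from \eqref{eq:plus}.

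\emph{Case 2: $\sum_iH(X_i;P)>\eta JP$.} Since $\kappa f\le\theta\chi P=\Delta M/4$, it suffices to prove that
\begin{equation}\label{eq:gain}
\bbE\,\calN_P(\omega,Y)\lesssim e^{(\gamma+\eps)P-\Delta M/2}\quad\text{or}\quad\bbE\,\calN_P(\omega,Y)\gtrsim e^{(\gamma-\eps)P+\Delta M/2}
\end{equation}
in case $(+)$ or $(-)$, respectively.

Take $\ell=\lceil12/\eta\rceil$ and sum the inequality of Lemma \ref{lem:entvar} over $s=L,L+\ell,\dots$ with $s<P$. As $H(X_i;L)\le\log3$, we get $H(X_i;P)\le\eta P/2+C_\ell\sum_sV_{X_i}(\lambda^s)$. Hence there is $s\in[L,P)$ with
\[
\sum_iV_{X_i}(\lambda^s)\ge\eta'J,\qquad\text{where }\eta'=\eta/(2C_\ell).
\]
Condition each $X_i$ on its cell in an independent copy of $\calG_{\lambda^s}$. The variables $W_i=4\lambda^{-2s}\Var(X_i\,|\,\text{cell})$ are independent and lie in $[0,1]$. By Hoeffding's inequality, $\sum_iW_i\ge\eta'J/2$ outside an event of probability at most $\exp(-\eta'^2J/2)$. Since $\calN_P\le m^P$, this event is negligible in \eqref{eq:gain}. So we may fix cells for which $\sum_iW_i\ge\eta'J/2$ and work conditionally on them.

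Put $n=s-M$ and write $Y=\bar y+\lambda^nU$, where $\bar y$ is the conditional mean of $Y$. Then $U$ is a sum of independent centred variables bounded by $\lambda^M$, and $\eta'/16\le\Var U\le1$. Split a word of length $P$ as $ww'w''$, with lengths $n$, $M/2$ and $n'=P-n-M/2\ge1$. We have $Y_w=\bar y_w+U$. The event $Y_{ww'}\in I(T^{n+M/2}\omega)$ is
\begin{equation}\label{eq:event}
\bar y_w+U\in t(w')+\lambda^{M/2}I(T^{n+M/2}\omega).
\end{equation}
By \eqref{eq:R}, the set on the right lies in $[-R,R]$.

In case $(-)$ this set contains an interval of length $\delta\lambda^{M/2}$. The error in \eqref{eq:BE} is $O(\lambda^M)$, and the relevant Gaussian density is bounded below on $[-2R,2R]$. So \eqref{eq:event} has probability $\gtrsim\lambda^{M/2}$ whenever $\bar y_w\in I(T^n\omega)$. Summing over these $w$ and over all $w',w''$, and using \eqref{eq:minus}, we obtain
\[
\bbE\,\calN_P(\omega,Y)\gtrsim\calN_n(\omega,\bar y)\,G_{M/2}(T^n\omega)\,e^{(\gamma-\eps)n'}\gtrsim e^{(\gamma-\eps)P+\Delta M/2}.
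\]

In case $(+)$, \eqref{eq:BE} shows that \eqref{eq:event} has probability $\lesssim\lambda^{M/2}(1+|\bar y_w|)^{-3}$. For each integer $j$, the words $w$ with $\bar y_w\in[j,j+1]$ have total weight at most $\calN_n(\omega,\bar y-j\lambda^n)$. Moreover, by \eqref{eq:R}, every word counted by $\calN_P(\omega,Y)$ satisfies \eqref{eq:event}. So \eqref{eq:plus} gives
\[
\bbE\,\calN_P(\omega,Y)\lesssim e^{(\gamma+\eps)n}\,G_{M/2}(T^n\omega)\,e^{(\gamma+\eps)n'}\lesssim e^{(\gamma+\eps)P-\Delta M/2}.
\]
This proves \eqref{eq:gain}.
\end{proof}

\subsection{Blocks and charges}

From now on $M$ is fixed. Let $J_0=\lfloor J/K\rfloor\ge J/(2K)$. We choose integers $n_1,\dots,n_{J_0}$ inductively. Put $d_1=0$ and
\[
d_j=\max\big(\{0\}\cup\{(k+1)n_{j'}:j'<j,\ k\in\calS_{n_{j'}}\}\big).
\]
Let $n_j$ be a multiple of $P$ and of $n_{j-1}$, so large that property (C) applies to it, that $\chi d_j+\log2\le c'n_j/4$, and that $\log(4R+2)<c'n_j$.

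A \emph{block of level $j$} is a set of positions $B=[b,b+n_j)\cap\bbZ$, where $b\ge0$ is a multiple of $n_j$. Any two blocks are nested or disjoint. We call $B$ \emph{active} at a time $\tau\in P\bbZ$ if
\[
\tau-b\ge n_j+d_j\qquad\text{and}\qquad\lfloor(\tau-b)/n_j\rfloor\in\calS_{n_j}.
\]

\begin{lemma}\label{lem:blocks}
At most $J$ blocks are active at time $\tau$. They are pairwise disjoint and lie in $[0,\tau)$. A block that was active at an earlier time is either contained in one of them or disjoint from all of them.
\end{lemma}

\begin{proof}
At most $K$ blocks of each level are active, and they are disjoint. Let $B=[b,b+n_j)$ be active at time $\tau$, and let $B'=[b',b'+n_{j'})$, with $j'>j$, be active at a time $\tau'\le\tau$. Then $\tau-b<d_{j'}$, and so $b'+n_{j'}\le\tau'-d_{j'}<b$. Thus $B'$ is disjoint from $B$. Both remaining assertions follow.
\end{proof}

Fix $\omega\in\Omega$. If a block $B=[b,b+n_j)$ is active at time $\tau$, we define a \emph{charge} $f_{B,\tau}$, which is a function of the word $z\in\Lambda^{n_j}(T^b\omega)$ occupying $B$. The definition is recursive in $\tau$. Here and below, the sign $\pm$ is that of the case under consideration. Put
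\[
\pi_{B,\tau}(z)=a(z)\exp\Big(\pm\kappa\sum f_{B',\tau'}(z|_{B'})\Big),
\]
where the sum runs over all $\tau'<\tau$ and all blocks $B'\subset B$ active at time $\tau'$. For $E\subset\bbR$ let $\pi_{B,\tau}[E]$ be the total weight of the words $z$ with $t(z)\in E$. Write $\sigma=\tau-b$. Let $E\in\calD_{\sigma+L}$ and $E'\in\calD_{\sigma+P}$ be the cells containing $t(z)$, and let $n_E$ be the number of cells of $\calD_{\sigma+P}$ inside $E$. Define
\[
f_{B,\tau}(z)=-\log\Big(\frac{\pi_{B,\tau}[E']}{2\,\pi_{B,\tau}[E]}+\frac1{2n_E}\Big).
\]
The charge has three properties.
\begin{enumerate}[(a)]
\item We have $0\le f_{B,\tau}\le\log(2n_E)\le\chi P$.
\item If $z$ has the law $\pi_{B,\tau}$ conditioned on $t(z)\in E$, then $\bbE f_{B,\tau}(z)\le H(t(z);\sigma+P)+\log2$.
\item For \emph{any} random word $z$, we have $\bbE f_{B,\tau}(z)\ge H(t(z);\sigma+P\,|\,\sigma+L)$.
\end{enumerate}
The first two are immediate. The third is Gibbs' inequality, since for fixed $E$ the numbers $e^{-f_{B,\tau}}$ form a probability vector indexed by the cells $E'\subset E$.

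For $\tau\in P\bbZ$ with $\tau\ge0$ and $w\in\Lambda^\tau(\omega)$, let $F_\tau(w)$ be the sum of the charges $f_{B,\tau'}(w|_B)$ over all $\tau'<\tau$ and all $B$ active at time $\tau'$. For $x\in\bbR$ define the \emph{charged count}
\[
Z_\tau(x)=\sum_{w\in\Lambda^\tau(\omega)}a(w)\,e^{\pm\kappa F_\tau(w)}\,\one\{x_w\in I(T^\tau\omega)\}.
\]

\begin{proposition}\label{prop:Z}
In case $(+)$ we have $Z_{\tau+P}(x)\le e^{(\gamma+3\eps)P}Z_\tau(x)$. In case $(-)$ we have $Z_{\tau+P}(x)\ge e^{(\gamma-3\eps)P}Z_\tau(x)$.
\end{proposition}

\begin{proof}
Let $B_1,\dots,B_{J'}$ be the blocks active at time $\tau$, and let $b_i$ be the first position of $B_i$. Write $\Pi(w)=a(w)e^{\pm\kappa F_\tau(w)}$ and $f(w)=\sum_if_{B_i,\tau}(w|_{B_i})$. Then
\begin{equation}\label{eq:step}
Z_{\tau+P}(x)=\sum_{w\in\Lambda^\tau(\omega)}\Pi(w)\,e^{\pm\kappa f(w)}\,\calN_P(T^\tau\omega,x_w).
\end{equation}
By Lemma \ref{lem:blocks}, $\Pi(w)$ is the product of the factors $\pi_{B_i,\tau}(w|_{B_i})$ and of a function of the letters outside $\bigcup_iB_i$.

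Partition $\Lambda^\tau(\omega)$ into classes by fixing the letters outside $\bigcup_iB_i$ and, for each $i$, the cell of $\calD_{\tau-b_i+L}$ containing $t(w|_{B_i})$. Normalize $\Pi$ to a probability measure on a class. The subwords $w|_{B_i}$ are then independent, and each has the law $\pi_{B_i,\tau}$ conditioned on its cell. On the class,
\[
x_w=y+\sum_iX_i,\qquad X_i=-\lambda^{b_i-\tau}t(w|_{B_i}),
\]
where $y$ is constant and each $X_i$ lies in an interval of length $\lambda^L$. We have $H(t(w|_{B_i});\tau-b_i+P)\le H(X_i;P)+\log3$. So by (a) and (b), the charges satisfy the hypotheses of Lemma \ref{lem:window}.

In case $(-)$, apply that lemma to each class containing a word with $x_w\in I(T^\tau\omega)$. The total $\Pi$-weight of these classes is at least $Z_\tau(x)$.

In case $(+)$, if a class contributes to \eqref{eq:step}, then by \eqref{eq:R} it contains a word with $|x_w|\le R-1$. Then all its words have $|x_w|\le R$. So the total $\Pi$-weight of the contributing classes is at most $Z_\tau(x)$, and the lemma applies again.
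\end{proof}

\subsection{Completion of the proof}

We now show that entropy forces a large total charge.

\begin{proposition}\label{prop:charge}
Let $N$ be a sufficiently large multiple of $n_{J_0}$, and let $\omega\in\Omega$ and $x\in\bbR$. Let $w$ be a random word in $\Lambda^N(\omega)$ with $|x_w|\le R$ almost surely and $H(w)\ge\gamma N/2$. Then $\kappa\,\bbE F_N(w)\ge5\eps N$.
\end{proposition}

\begin{proof}
Fix a level $j$ and write $n=n_j$. Choose a block $B=[b,b+n)\subset[0,N)$ of this level uniformly at random, and condition on the prefix $w|_{[0,b)}$. Let $z$ be the word $w|_B$ under this conditional law.

By the chain rule, the average of $H(z)$ is at least $\gamma n/2$. Since $H(z)\le n\log m$, we have $H(z)\ge\gamma n/4\ge cn$ with probability at least $\gamma/(4\log m)=3c$. By (C1), $T^b\omega\notin\Omega_n$ with probability at most $c$. For large $N$, the probability that $b+d_{j+1}>N$ is also at most $c$; here $d_{J_0+1}$ is defined by the same formula as the other $d_j$. So with probability at least $c$, (C2) gives $k\in\calS_n$ with $b+(k+1)n\le N$ and
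\begin{equation}\label{eq:burst}
H(t(z);(k+1)n\,|\,kn)\ge c'n .
\end{equation}
By \eqref{eq:R}, $t(z)$ lies in an interval of length $2R\lambda^n$. Hence $H(t(z);n)\le\log(4R+2)<c'n$, and so $k\ge1$.

Split the range of scales $[kn,(k+1)n]$ into windows $[\sigma,\sigma+P]$ with $\sigma\in P\bbZ$. By \eqref{eq:trivial}, the windows with $\sigma<n+d_j$ contribute at most $\chi d_j+\log2\le c'n/4$ to \eqref{eq:burst}. The initial parts $[\sigma,\sigma+L]$ of all the windows contribute at most
\[
\frac nP(\chi L+\log2)\le\frac{c'n}4,
\]
by the choice of $C_1$ and $M$. If $\sigma\ge n+d_j$, then $B$ is active at time $b+\sigma<N$. So by (c), the conditional expectation of the total charge of $B$ is at least $c'n/2$.

Charges are nonnegative, so the $N/n$ blocks of level $j$ contribute at least $cc'N/2$ to $\bbE F_N(w)$. Summing over the levels,
\[
\kappa\,\bbE F_N(w)\ge\frac\theta J\cdot\frac J{2K}\cdot\frac{cc'N}2\ge5\eps N.\qedhere
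\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Let $N$ be as in Proposition \ref{prop:charge}.

In case $(-)$, take any $\omega$ and any $x\in I(\omega)$. Then $Z_0(x)=1$, so $\log Z_N(x)\ge(\gamma-3\eps)N\ge\gamma N/2$ by Proposition \ref{prop:Z}. Choose $w$ at random, with probability proportional to its term in $Z_N(x)$. Then
\[
\log Z_N(x)=H(w)+\bbE\log a(w)-\kappa\,\bbE F_N(w).
\]
Since $a\le1$ and $F_N\ge0$, this gives $H(w)\ge\gamma N/2$. By Gibbs' inequality and Proposition \ref{prop:charge},
\[
\log\calN_N(\omega,x)\ge H(w)+\bbE\log a(w)=\log Z_N(x)+\kappa\,\bbE F_N(w)\ge(\gamma+2\eps)N .
\]
This holds for all $\omega$, all $x\in I(\omega)$ and arbitrarily large $N$, contrary to the definition of $\gamma=\gamma^-(I)$.

In case $(+)$, by submultiplicativity we can choose $\omega$ and $x$ with $\calN_N(\omega,x)\ge\frac12e^{\gamma N}$. Choose $w$ at random, with probability proportional to its term in $\calN_N(\omega,x)$. Then $H(w)\ge\log\calN_N(\omega,x)\ge\gamma N/2$. By Jensen's inequality and Proposition \ref{prop:charge},
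\[
Z_N(x)=\calN_N(\omega,x)\,\bbE e^{\kappa F_N(w)}\ge\tfrac12e^{(\gamma+5\eps)N}.
\]
But Proposition \ref{prop:Z} gives $Z_N(x)\le e^{(\gamma+3\eps)N}$, a contradiction for large $N$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Here $\Omega$ is a single point and we take $\Omega_n=\Omega$, so only (C2) needs proof. As there are no exact overlaps, $H(t(z))=H(z)$ for every random word $z$ of length $n$.

We shall use the following count. A sum of $k$ numbers of the form $\lambda^it(w)$, with $0\le i<n$ and $w$ of length $n$, is determined by how often each digit occurs at each of $2n$ positions. So if $S$ is a random sum of this form, then
\begin{equation}\label{eq:count}
H(S)\le2mn\log(k+1).
\end{equation}

\begin{lemma}\label{lem:burst}
For every $c>0$ there is $c'>0$ such that the following holds for all large $n$. If $z$ is a random word of length $n$ with $H(z)\ge cn$, then $H(t(z);(k+1)n\,|\,kn)\ge c'n$ for some $k\in\bbZ$.
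\end{lemma}

\begin{proof}
Put $X=t(z)$. Choose $k_1$ with $2m\log(k_1+1)\le ck_1/2$. Applying Theorem \ref{thm:KK} and \eqref{eq:count} to $k_1$ independent copies of $X$, we get
\[
\calE(X)\ge c_1n,\qquad\text{where }c_1=c/(60k_1).
\]
Define
\[
\overline V(r)=\frac1n\sum_{i=0}^{n-1}V_{\lambda^iX}(r)=\frac1n\sum_{i=0}^{n-1}V_X(\lambda^{-i}r),
\]
so that $\int_0^\infty\overline V(r)\,dr/r=\calE(X)$. Choose $k_2$ with $c_1k_2/32>2m\log(k_2+1)$. We claim that $\overline V(r)>1/k_2$ for some $r>0$.

Suppose not. Let $X_1,\dots,X_{k_2}$ be copies of $X$ and let $i_1,\dots,i_{k_2}$ be uniform in $\{0,\dots,n-1\}$, all independent. Conditionally on the shifts $i_j$, apply Lemma \ref{lem:varent} to $S=\sum_j\lambda^{i_j}X_j$. When we also average over the shifts, the variables $W_j$ of that lemma become independent and identically distributed in $[0,1]$, with mean $\overline V(r)$. Hence
\[
\bbE\min\Big\{1,\sum_jW_j\Big\}\ge1-\bbE\prod_j(1-W_j)\ge1-e^{-k_2\overline V(r)}\ge\frac{k_2\overline V(r)}2 .
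\]
Integrating in $r$ and using \eqref{eq:GSV}, we obtain
\[
H(S\,|\,i_1,\dots,i_{k_2})\ge\frac{k_2}{32}\,\calE(X)\ge\frac{c_1k_2}{32}\,n .
\]
This contradicts \eqref{eq:count} and proves the claim.

Fix $r$ with $\overline V(r)>1/k_2$. Since $r^2m_X(r)$ is nondecreasing, \eqref{eq:GSV} and Lemma \ref{lem:varent} give
\[
h_X(r)-h_X(\lambda^{-n}r)\ge\lambda^2\chi\sum_{i=0}^{n-1}m_X(\lambda^{-i}r)\ge\frac{\lambda^2\chi}{16k_2}\,n=:3c'n .
\]
By \eqref{eq:compare}, $H(X;s+n\,|\,s)\ge3c'n-O(1)$ for some integer $s$. The range $[s,s+n]$ is covered by two ranges of the form $[kn,(k+1)n]$, and for large $n$ one of them has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Given $c$, let $c'$ be as in Lemma \ref{lem:burst}. Let $\calS_n$ be the set of all $k\in\bbZ$ for which some random word $z_k$ of length $n$ satisfies $H(t(z_k);(k+1)n\,|\,kn)\ge c'n$. By the lemma, (C2) holds for this set. It remains to bound $\#\calS_n$.

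Let $\calS\subset\calS_n$ be finite. Take the words $z_k$, $k\in\calS$, to be independent, and put $S=\sum_{k\in\calS}t(z_k)$. By \eqref{eq:count} and \eqref{eq:convolution}, for large $n$,
\[
2mn\log(\#\calS+1)\ge H(S)\ge\sum_{k\in\calS}H(S;(k+1)n\,|\,kn)\ge\#\calS\cdot\frac{c'n}2 .
\]
So $\#\calS$ is bounded by a constant $K$ depending only on $m$ and $c'$.
\end{proof}

\end{document}
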